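\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newcommand{\BR}{\mathbb{R}}
\newcommand{\MP}{\mathbf{P}}
\newcommand{\ME}{\mathbf{E}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\lVert#1\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{exm}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Ergodic Theory of Competing Brownian Particles]{Ergodic Theory of Infinite Systems\\ of Competing Brownian Particles\\ with Arbitrary Diffusion Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

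\begin{abstract}
We study infinitely many Brownian particles on the line, with drift and diffusion coefficients determined by their ranks. We assume only that these coefficients are bounded, and that the diffusion coefficients are bounded away from zero. Thus triple and multiple collisions are allowed, and no formula for a stationary distribution is available. We construct a one-parameter family of stationary gap distributions, prove that every stationary gap distribution is a mixture of these, and give an explicit necessary and sufficient condition on the initial positions for convergence to each of them. This answers questions of Sarantsev (2017).
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A preview of the results}

Take infinitely many particles on the real line, placed so that they can be ranked from the left. For as long as a particle holds rank $k$, let it diffuse with drift coefficient $g_k$ and diffusion coefficient $\si_k^2$. Write $Y_1(t) \le Y_2(t) \le \ldots$ for the ranked positions, and $Z_k = Y_{k+1} - Y_k$ for the gaps. Formal definitions are in Section 2.

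There are two basic questions about the long-time behavior of such a system. Which distributions are stationary for the gap process $Z$? From which initial positions $y_n = Y_n(0)$ does $Z(t)$ converge to a given one of them? We answer both, for all bounded sequences $(g_k)$ and all sequences $(\si_k)$ bounded away from zero and infinity. Here is a special case.

\begin{thm}\label{preview}
Let $g_1 = 1$ and $g_2 = g_3 = \ldots = 0$. Let $(\si_k)$ be bounded away from zero and infinity, with $(\si_1^2 + \ldots + \si_n^2)/n \to \si^2$. There are probability measures $\pi_v$, $v \le 0$, whose mixtures are exactly the stationary gap distributions. The process $Z(t)$ converges weakly to $\pi_v$ if and only if
$$
\lim_{n \to \infty}\frac{\log n}{y_n} = \frac{2|v|}{\si^2}.
$$
\end{thm}

The parameter $v$ is the speed of the lowest particle. In the general case, no averages are assumed to converge. The answer is then expressed through the numbers
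\begin{equation}\label{Q}
G_n := g_1 + \ldots + g_n,\qquad v_* := \inf_{n \ge 1}\frac{G_n}{n},\qquad
Q_n(v) := \sum_{k=1}^n\frac{\si_k^2}{2(G_k - kv)},\quad v < v_*.
\end{equation}
For each $v < v_*$ there is one extremal stationary gap distribution with speed $v$. Its domain of attraction consists of the configurations with $y_n/Q_n(v) \to 1$. There is one further extremal distribution if the infimum in \eqref{Q} is not attained, and none otherwise. So the domains of attraction are explicit, although the distributions themselves are not.

\subsection{Relation to previous results}

A system of competing Brownian particles avoids triple collisions exactly when the sequence $(\si_k^2)$ is concave; see \cite{S15} for finite systems and \cite{S17} for infinite ones. Bruggeman and Sarantsev \cite{BS} went beyond concavity: they treated the gap process as a reflected Brownian motion in an orthant, and found conditions which exclude collisions of a given pattern. We start from the same description and ask how the system behaves in the long run, whichever collisions occur.

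Most of what is known about this question concerns unit diffusion coefficients, where stationary gaps are independent and exponential. Pal and Pitman \cite{PP} found one such distribution for the infinite Atlas model. Sarantsev and Tsai \cite{ST} found a one-parameter family, and Tsai \cite{T} showed that in the Atlas model these correspond to positions which are stationary in a moving frame. Banerjee and Budhiraja \cite{BB24} proved that the members of the family are extremal. Dembo, Jara and Olla \cite{DJO} gave sufficient conditions for convergence to the Pal--Pitman distribution. Sufficient conditions for time-averaged convergence to each member of the Atlas family are in \cite{BB22}. For independent particles, the stationary gap distributions were characterized by Ruzmaikina and Aizenman \cite{RA}.

The product form requires $\si_k^2$ to be linear in $k$, which for a bounded sequence means constant. For general diffusion coefficients, the closest work is \cite{S17}. There one stationary distribution is obtained as a limit of finite systems, and it is shown to attract the initial distributions which dominate it. Whether other stationary distributions exist, and what the domains of attraction are, is left open; see questions (c) and (e) in the introduction of \cite{S17}. Theorems~\ref{stat} and~\ref{doa} settle these questions for symmetric collisions. Asymmetric collisions are not treated here.

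\subsection{Outline of the proofs}

First, we construct stationary systems. At high ranks, the number of particles to the left of a point nearly solves a nonlinear diffusion equation, which has a travelling wave for each speed $v < v_*$. An energy estimate shows that the particles follow this wave for one unit of time, with an error which decays as a power of the rank. Errors at low ranks are forgotten exponentially fast. Therefore a system started on the wave in the remote past converges.

Second, we study the \emph{packed system} of $m$ particles started from one point. The dynamics is concave in the initial condition. Together with the stationary systems, this gives a law of large numbers for its lowest particle.

Third, we pass from speeds to gaps. Drive the packed system and any other system by the same Brownian motions. The difference of their gap sequences changes sign at most once. Consequently, if two systems move at different speeds, then the first gaps of a suitable packed system lie between theirs. This traps a system of speed $v$ between the stationary systems of speeds $v \pm \eps$.

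Several ingredients adapt known ideas. The nonlinear equation is the large-system limit from \cite{Sh, JR}, and our energy is the usual $H^{-1}$ energy for such equations. Starting in the remote past, and comparing point sources with stationary solutions, are familiar from the random Burgers equation and last-passage percolation \cite{BCK, GRS}. The count of sign changes is a form of the Sturm property of cooperative tridiagonal systems \cite{Sm}. Lemma~\ref{super} follows the pattern of convergence proofs for monotone schemes \cite{BaS}.

\subsection{Motivation}

In the market models of \cite{BFK}, the gaps describe the distribution of capital among ranked stocks. As discussed in \cite{BS}, volatilities in such models should vary monotonically with rank, being larger for smaller stocks. An infinite positive sequence which decreases and is not constant cannot be concave. So for infinite systems this natural choice produces triple collisions, and falls outside the product-form theory.

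\subsection{Organization of the paper}

Section 2 gives the definitions, the main results and examples. Section 3 collects comparison and moment estimates. Stationary systems are constructed in Section 4, and packed systems are studied in Section 5. The main results are proved in Section 6. Three pathwise lemmas are proved in the Appendix.

\section{Formal Definitions and Main Results}

\subsection{Notation}

A \emph{configuration} is a nondecreasing sequence $y = (y_k)_{k \ge 1}$ with values in $(-\infty, \infty]$. An infinite entry stands for an absent particle. Its gaps are $z_k = y_{k+1} - y_k$, with $z_k = \infty$ if $y_{k+1} = \infty$. The truncation $y^{(N)}$ is obtained by removing the particles of ranks above $N$. Sequences are compared componentwise, and $y + c$ means that $c$ is added to each entry. We put
$$
\ol{y}_k := \frac{y_1 + \ldots + y_k}{k},\qquad \norm{y} := \sup_{k \ge 1}|\ol{y}_k|.
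$$
Weak convergence $\Rightarrow$ on $\BR_+^{\infty}$ refers to the product topology, and $\preceq$ is the stochastic order. We write $O_P$ and $o_P$ for orders of magnitude in probability. ``With high probability'' means with probability tending to one. Positive constants $c, C$ may change from line to line.

\subsection{Definitions}

Throughout, we assume that for some $\kappa \ge 1$,
\begin{equation}\label{bdd}
|g_k| \le \kappa,\qquad \kappa^{-1} \le \si_k \le \kappa,\qquad k \ge 1.
\end{equation}
Let $B_1, B_2, \ldots$ be independent two-sided standard Brownian motions. The system of $N$ ranked particles started from $y^{(N)}$ is the ordered solution of
\begin{equation}\label{SDE}
Y_k(t) = y_k + g_kt + \si_kB_k(t) + \tfrac12L_{k-1}(t) - \tfrac12L_k(t),\qquad k = 1, \ldots, N.
\end{equation}
Here $L_0 = L_N = 0$. The other $L_k$ are continuous and nondecreasing, start from zero, and increase only when $Z_k = Y_{k+1} - Y_k$ vanishes. This problem has a unique solution $Y^{(N)}$ for all continuous driving paths \cite{HR}. It has the law of the ranked particles in the rank-based stochastic differential equation, whether or not there are multiple collisions; see \cite[Sections 4.2 and 5]{BS}.

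\begin{defn}
A configuration $y$ is \emph{admissible} if all $y_k$ are finite and $\sum_k e^{-\alpha y_k^2} < \infty$ for all $\alpha > 0$. We identify a gap sequence with the configuration which has these gaps and $y_1 = 0$.
\end{defn}

We use the following known facts; see \cite[Sections 2 and 3]{S17}.

\begin{prop}\label{known}
(a) For admissible $y$, the systems $Y^{(N)}$ a.s. decrease, as $N \to \infty$, to a continuous process $Y$ which solves \eqref{SDE} for all $k \ge 1$, with processes $L_k$ as above.

(b) Suppose $G_k/k > G_N/N$ for all $k < N$. Then the gap process of $N$ particles has a unique stationary distribution $\pi^{(N)}$, and converges weakly to it from every initial condition.
\end{prop}

\begin{defn}
The process $Y$ in Proposition~\ref{known}(a) is the \emph{infinite system} started from $y$. A \emph{stationary gap distribution} is a probability measure $\nu$ on admissible gap sequences such that $Z(0) \sim \nu$, independently of the future increments of the $B_k$, implies $Z(t) \sim \nu$ for all $t > 0$.
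\end{defn}

This system is called the \emph{approximative version} in \cite{S17}. In law, it is the ranked process of the infinite system of named particles constructed there. We write $\Phi_{s,t}y$ for the state at time $t$ of the finite or infinite system started from $y$ at time $s$.

\subsection{Stationary gap distributions}

Recall \eqref{Q}. The set of possible speeds is
$$
\CV := \{v \in \BR : G_n > nv \text{ for all } n \ge 1\}.
$$
It equals $(-\infty, v_*)$ if the infimum in \eqref{Q} is attained, and $(-\infty, v_*]$ otherwise. Define sets of admissible configurations by
\begin{align*}
D_v &:= \Bigl\{y : \lim_{n \to \infty} y_n/Q_n(v) = 1\Bigr\}, && v < v_*,\\
D_{v_*} &:= \Bigl\{y : \liminf_{n \to \infty} y_n/Q_n(v) \ge 1 \text{ for all } v < v_*\Bigr\}, && \text{if } v_* \in \CV.
\end{align*}
For $v$ in a compact subset of $(-\infty, v_*)$, we have $ck \le G_k - kv \le Ck$. Hence each of the sequences $f = Q(v), Q'(v), Q''(v)$, with derivatives taken in $v$, satisfies
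\begin{equation}\label{reg}
c \le f_1 \le C,\qquad c\log(k/j) \le f_k - f_j \le C\log(k/j),\quad 1 \le j \le k.
\end{equation}
In particular, $0 \le f_k - \ol{f}_k \le C$, and the sets $D_v$ are disjoint.

\begin{thm}\label{stat}
Assume \eqref{bdd}.

(a) For each $v \in \CV$ there is exactly one stationary gap distribution $\pi_v$ with $\pi_v(D_v) = 1$. The family $(\pi_v)$ is weakly continuous and stochastically increasing.

(b) For $v < v_*$ there is a system $W^v$ with gap distribution $\pi_v$ such that $W^v(t) - vt$ is a stationary process and $\sup_k|W^v_k(0) - Q_k(v)| < \infty$ a.s.

(c) The stationary gap distributions are exactly the mixtures $\int_{\CV}\pi_v\,\rho(\md v)$, where $\rho$ is a probability measure on $\CV$. The mixture determines $\rho$.
\end{thm}

\subsection{Domains of attraction}

\begin{thm}\label{doa}
Assume \eqref{bdd}. Start the system from an admissible $y$, and let $v \in \CV$. The following are equivalent:

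(i) $y \in D_v$;

(ii) $Y_1(t)/t \to v$ in probability as $t \to \infty$;

(iii) $Z(t) \Rightarrow \pi_v$ as $t \to \infty$.

\noindent If $y$ lies in none of the sets $D_v$, then either $Z(t)$ has no weak limit, or every gap tends to zero in probability.
\end{thm}

The proof also shows that solutions synchronize: for two initial conditions in $D_v$ and the same driving Brownian motions, the difference of the $k$th gaps tends to zero in probability.

\subsection{Examples}

\begin{exm}
\emph{Convergent averages.} If $G_n/n \to g$ and $(\si_1^2 + \ldots + \si_n^2)/n \to \si^2$, then summation by parts gives $Q_n(v) \sim \si^2\log n/(2(g - v))$. This covers periodic coefficients and almost all bounded i.i.d. coefficients satisfying \eqref{bdd}. With $G_n \equiv 1$ it gives Theorem~\ref{preview}.
\end{exm}

\begin{exm}
\emph{Unit diffusion coefficients.} In the setting of \cite{ST}, the product of exponential distributions with rates $2(G_k - kv)$ is stationary. For $v < v_*$ it is carried by $D_v$, so it equals $\pi_v$.
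\end{exm}

\begin{exm}
\emph{No averages.} Let $G_n \equiv 1$, and let $\si_k^2$ be $1$ or $2$ according to the parity of $\lfloor\log\log(k+2)\rfloor$. Then $Q_n(v)/\log n$ has no limit. The stationary distributions $\pi_v$, $v \le 0$, still exist, but none of them attracts a configuration $y_n = a\log n$, $a > 0$.
\end{exm}

\section{Comparison and Moment Estimates}

From now on, all systems are driven by the same Brownian motions. In this section, $Y$ and $Y'$ start from configurations $y$ and $y'$ which are admissible or have finitely many particles. The first three lemmas are proved in the Appendix. Parts (a) and (b) of the first one are known \cite{S19}.

\begin{lemma}\label{comp}
(a) If $a \in \BR$ and $y \le y' + a$, then $Y(t) \le Y'(t) + a$.

(b) If $z \le z'$, then $Z(t) \le Z'(t)$, and each $L_k - L'_k$ is nondecreasing.

(c) Let $a \in \BR$ and $b \ge 0$. If $\ol{y}_k \le \ol{y}'_k + a + b/k$ for all $k$, then the same holds for $Y(t)$ and $Y'(t)$. In particular, $\norm{Y(t) - Y'(t)} \le \norm{y - y'}$ for infinite systems.

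(d) Each $\ol{Y}_k(t)$ is a concave function of $y$.

(e) For $r \le s \le t$, we have $\Phi_{r,t}y = \Phi_{s,t}\Phi_{r,s}y$.
\end{lemma}

The \emph{packed system} $U^m$ consists of $m$ particles started from $0$ at time $0$. Denote its gaps by $Z^U$.

\begin{lemma}\label{sign}
Let $Y$ be an infinite system, and let $0 \le s < t$ and $K \le m$.

(a) If $U^m_1(t) - U^m_1(s) > Y_1(t) - Y_1(s)$, then $Z_k(t) \le Z^U_k(t)$ for all $k < m$.

(b) If $U^m_1(t) - U^m_1(s) < Y_1(t) - Y_K(s)$, then $Z_k(s) \ge Z^U_k(s)$ for all $k < K$.
\end{lemma}

\begin{lemma}\label{conc}
Let $y$ be deterministic, and let $b$ be a median of $\ol{Y}_k(t)$. Then
$$
\MP\bigl(|\ol{Y}_k(t) - b| > x\bigr) \le 2\exp\bigl(-kx^2/(2\kappa^2t)\bigr),\qquad x > 0.
$$
\end{lemma}

If It\^o's formula is applied to a symmetric $C^2$ function of a finite system, the terms with $\md L_k$ cancel. Indeed, the $k$th and $(k+1)$st partial derivatives agree when $Y_k = Y_{k+1}$. This is why multiple collisions play no role in what follows.

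\begin{lemma}\label{expo}
Let $\theta > 0$. For $y \le y'$, put $\Xi(t) := \sum_k\bigl(e^{-\theta Y_k(t)} - e^{-\theta Y'_k(t)}\bigr)$.

(a) We have $\ME\,\Xi(t) \le e^{(\kappa\theta + \kappa^2\theta^2/2)t}\,\Xi(0)$.

(b) Suppose that $G_n \ge \gamma n > 0$ for all $n$, that $y' - y$ is finite and nonincreasing, and that $\theta = \gamma/\kappa^2$. Then $\ME\,\Xi(t) \le e^{-\gamma\theta t/2}\,\Xi(0)$.

(c) There is a constant $C_{\theta}$ such that, for $J \ge 2k$, with probability at least $1 - 3e^{-t}$,
$$
\ol{Y}^{(J)}_k(t) - \ol{Y}_k(t) \le \frac{e^{C_{\theta}t}}{\theta k}\sum_{j > J}e^{-\theta(y_j - y_{2k})}.
$$
\end{lemma}

\begin{proof}
By Fatou's lemma, it suffices to prove (a) and (b) for finite systems. The summands $\Xi_k$ of $\Xi$ are nonnegative, and the drift of $\Xi$ is $\sum_k a_k\Xi_k$, where $a_k = -\theta g_k + \theta^2\si_k^2/2$. This gives (a).

In case (b), the sequence $Y' - Y$ stays nonincreasing by Lemma~\ref{comp}(b). Hence $\Xi_k = e^{-\theta Y'_k}(e^{\theta(Y'_k - Y_k)} - 1)$ is nonincreasing in $k$. Since $a_1 + \ldots + a_n \le -n\gamma\theta/2$, summation by parts bounds the drift by $-\gamma\theta\,\Xi/2$.

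For (c), It\^o's formula gives $\ME\sum_{i \le 2k}\exp(Y_i^{(2k)}(t)) \le 2k\,e^{y_{2k} + Ct}$. At least $k$ terms of this sum are no smaller than $\exp(Y^{(J)}_k(t))$. So $Y_k^{(J)}(t) \le y_{2k} + (C+1)t$ with probability at least $1 - 2e^{-t}$. With $y' = y^{(J)}$, convexity of the exponential gives
$$
\theta k\bigl(\ol{Y}^{(J)}_k(t) - \ol{Y}_k(t)\bigr) \le \exp\bigl(\theta Y^{(J)}_k(t)\bigr)\,\Xi(t).
$$
Now apply (a) and Markov's inequality.
\end{proof}

\section{Stationary Systems}

\subsection{Main result}

\begin{prop}\label{constr}
For each $v < v_*$ there is a configuration $q(v)$, with $q_k(v) - Q_k(v)$ bounded and with gaps nondecreasing in $v$, such that the limits
$$
W^v(t) := \lim_{s \to \infty}\Phi_{-s,t}\bigl(q(v) - vs\bigr)
$$
exist in probability, in the norm $\norm{\cdot}$. The process $W^v(t) - vt$ is stationary, and $W^v(t) = \Phi_{s,t}W^v(s)$ a.s. for $s \le t$. Moreover, $\norm{W^v(0) - q(v)}$ is a.s. finite. It is tight uniformly over coefficients and speeds which satisfy \eqref{bdd}, $|v| \le \kappa$ and $v_* - v \ge \gamma$, for fixed $\kappa$ and $\gamma > 0$.
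\end{prop}

Comparing with $W^v$ by Lemma~\ref{comp}(c), we obtain, for each $v < v_*$,
\begin{equation}\label{wave}
\norm{\Phi_{s,t}Q(v) - Q(v) - v(t - s)} = O_P(1)\quad\text{uniformly in } s \le t.
\end{equation}

Subtracting $v$ from every $g_k$ replaces $Y(t)$ by $Y(t) - vt$. So in the next two subsections we take $v = 0$, enlarge $\kappa$, and assume that $G_n \ge \gamma n$ for all $n$. Constants there depend only on $\kappa$ and $\gamma$.

\subsection{The travelling wave}

Let $G$ and $\Sigma$ be the piecewise linear functions on $\BR_+$ which vanish at $0$ and satisfy $G(n) = G_n$ and $\Sigma(n) = \si_1^2 + \ldots + \si_n^2$. Put
$$
X(r) := \int_1^r\frac{\Sigma'(p)}{2G(p)}\,\md p,\quad r > 0;\qquad q_k := \int_{k-1}^kX(r)\,\md r.
$$
Since $1/G(p) = 1/G_k + O(k^{-2})$ on $[k-1, k]$ for $k \ge 2$, we have $|q_k - Q_k(0)| \le C$. For general $v$, the function $G(p)$ is replaced by $G(p) - vp$, so the gaps of $q$ increase with $v$.

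Let $u : \BR \to (0, \infty)$ be the inverse of $X$. Then, almost everywhere,
\begin{equation}\label{ode}
\frac{\md}{\md x}\Sigma(u(x)) = 2G(u(x)),\qquad cu \le u' \le Cu.
\end{equation}
Define
$$
\CN_y(x) := \#\{k : y_k \le x\},\qquad H_y(x) := \sum_k(x - y_k)^+,\qquad H_*(x) := \int_{-\infty}^xu(x')\,\md x'.
$$
These functions are related to the averages by
\begin{equation}\label{leg}
k\ol{y}_k = \max_x\bigl(kx - H_y(x)\bigr),\qquad k\ol{q}_k = \max_x\bigl(kx - H_*(x)\bigr),
\end{equation}
and the second maximum is attained at $X(k)$. Also $|\CN_q - u| \le 1$, so that
$$
|H_q(x) - H_*(x)| \le C(1 + x^+) \le C\sqrt{1 + u(x)}.
$$

\begin{lemma}\label{step}
Let $Y$ start from $q$, and let $0 \le t \le 1$. Then $\xi := \sup_kk^{2/5}|\ol{Y}_k(t) - \ol{q}_k|$ satisfies $\MP(\xi > x) \le Ce^{-cx^2}$ for $x > 0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{conc} and a union bound, it suffices to show for each $k$ that $|\ol{Y}_k(t) - \ol{q}_k| \le Ck^{-2/5}$ with probability greater than $1/2$. For bounded $k$, the upper bound follows from $L_k \ge 0$, and the lower bound from Lemma~\ref{expo}(a) with $y' \equiv \infty$ and large $\theta$. So let $k$ be large.

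\emph{Step 1: an energy estimate.} Put $x_0 := X(k)$ and $\omega(x) := e^{-\theta|x - x_0|}$. By \eqref{ode}, we can fix $\theta$ so large that $\int u^2\omega < \infty$ and $\int(1 + u)\omega \le Ck$. For a finite configuration $y$, write $F := H_y - H_*$ and $\CN := \CN_y$, and define $V(y) := \int F^2\omega\,\md x$. This is a symmetric $C^2$ function of $y$, with
$$
\partial_iV = -2\int_{y_i}^{\infty}F\omega,\qquad
\partial_i^2V = 2F(y_i)\omega(y_i) + 2\int_{y_i}^{\infty}\omega.
$$
Hence the drift of $V(Y^{(N)})$ equals
$$
-2\int G(\CN)F\omega\,\md x + \int F\omega\,\md\Sigma(\CN) + \int\Sigma(\CN)\omega\,\md x.
$$
By \eqref{ode}, the first two terms would cancel if $\CN$ were replaced by $u$. Subtract this identity and integrate by parts, using $F' = \CN - u$. The drift becomes
$$
-2\int\bigl(G(\CN) - G(u)\bigr)F\omega - \int\bigl(\Sigma(\CN) - \Sigma(u)\bigr)\bigl((\CN - u)\omega + F\omega'\bigr) + \int\Sigma(\CN)\omega.
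$$
The functions $G$ and $\Sigma$ are Lipschitz, and $\Sigma' \ge \kappa^{-2}$. So the drift is at most
$$
-\kappa^{-2}\int(\CN - u)^2\omega + C\int|\CN - u|\,(|F| + 1)\,\omega + C\int u\omega \le CV + Ck.
$$
Moreover, $V(q^{(N)}) \to \int(H_q - H_*)^2\omega \le Ck$. Gronwall's and Fatou's lemmas now give $\ME\int(H_{Y(t)} - H_*)^2\omega \le Ck$. Thus, with probability at least $3/4$, the function $F = H_{Y(t)} - H_*$ satisfies
\begin{equation}\label{L2}
\int_{x_0 - 1}^{x_0 + 1}F^2\,\md x \le Ck.
\end{equation}

\emph{Step 2: a pointwise estimate.} On $[x_0 - 1, x_0 + 1]$ we have $ck \le H_*'' \le Ck$, and $H_{Y(t)}$ is convex. Therefore, for $|x - x_0| \le 1/2$ and $0 < r \le 1/4$,
$$
2F(x + r) - F(x + 2r) - Ckr^2 \le F(x) \le \tfrac12\bigl(F(x - r) + F(x + r)\bigr) + Ckr^2.
$$
Average over $0 < r < k^{-1/5}$, and use \eqref{L2} with the Cauchy--Schwarz inequality. We get $|F(x)| \le Ck^{3/5}$ for $|x - x_0| \le 1/2$.

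At $x_0 \pm 1/2$, the function $kx - H_*(x)$ is below its maximum by at least $ck$. So for large $k$, the concave function $kx - H_{Y(t)}(x)$ attains its maximum between these two points. By \eqref{leg}, $k|\ol{Y}_k(t) - \ol{q}_k| \le Ck^{3/5}$.
\end{proof}

\subsection{Proof of Proposition~\ref{constr}}

Let $n \ge 2$ be an integer, and let $n \le s \le n + 1$.

\emph{Step 1: a rough bound.} Cut $[-s, 0]$ into at most $n + 1$ intervals of length at most one, and let $\xi_i$ be the variable from Lemma~\ref{step} for the $i$th interval. For all $j$ and $k$, we have $k^{-2/5} \le j^{-2/5} + j^{3/5}/k$. Move the starting time across these intervals one at a time. By Lemma~\ref{comp}(c) and (e),
\begin{equation}\label{rough}
\bigl|\ol{(\Phi_{-s,0}q)}_j - \ol{q}_j\bigr| \le 2j^{-2/5}\sum_i\xi_i,\qquad j \ge 1.
\end{equation}
The lowest particle lies below every average. Taking $j = n^{10}$ and using Markov's inequality, we get
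\begin{equation}\label{logn}
\MP\bigl((\Phi_{-s,0}q)_1 > C\log n\bigr) \le Cn^{-3}.
\end{equation}

\emph{Step 2: forgetting the low ranks.} Put $y := \Phi_{-s,-n}q$, so that $|\ol{y}_k - \ol{q}_k| \le \xi k^{-2/5}$ with $\xi$ as in Lemma~\ref{step}. Let $\theta = \gamma/\kappa^2$, and define $\eta$ by $(1 + 2\theta)\eta = \gamma\theta/4$. Put $j := \lceil e^{\eta n}\rceil$. For $w \in \{q, y\}$, let $w^-$ be obtained from $w$ by moving its first $j$ particles to the left by $\eta n$. This lowers the $k$th average by $\eta n\min(1, j/k)$. So on the event $\{\xi \le \eta n\}$ we have, for all $k$,
\begin{equation}\label{cross}
\ol{q^-}_k - \eta nj^{-2/5} \le \ol{y}_k,\qquad \ol{y^-}_k - \eta nj^{-2/5} \le \ol{q}_k.
\end{equation}

Apply Lemma~\ref{expo}(b) to the pair $w^- \le w$ on the time interval $[-n, 0]$, conditionally on the past. On $\{\xi \le \eta n\}$, the initial value of $\Xi$ is at most $Ce^{(1 + 2\theta)\eta n}$. Hence its final value $\Xi_{\mathrm{fin}}$ satisfies $\ME[\Xi_{\mathrm{fin}};\, \xi \le \eta n] \le Ce^{-\gamma\theta n/4}$.

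The sequence $\Phi_{-n,0}w - \Phi_{-n,0}w^-$ is nonnegative and nonincreasing. Its first entry is at most
$$
\theta^{-1}\exp\bigl(\theta(\Phi_{-n,0}w)_1\bigr)\,\Xi_{\mathrm{fin}}.
$$
By \eqref{logn}, the whole sequence is therefore at most $Ce^{-cn}$, outside an event of probability $Cn^{-3}$. Combining this with \eqref{cross} and Lemma~\ref{comp}(c), we obtain
$$
\MP\bigl(\norm{\Phi_{-s,0}q - \Phi_{-n,0}q} > Ce^{-cn}\bigr) \le Cn^{-3}.
$$

\emph{Step 3: the limit.} By the Borel--Cantelli lemma, $\Phi_{-n,0}q$ converges a.s. in norm. The same estimate shows that $\Phi_{-s,0}q$ converges in probability, for real $s \to \infty$, to the same limit $W(0)$. It also gives $\MP(\norm{W(0) - \Phi_{-n,0}q} > C) \le Cn^{-2}$. With \eqref{rough}, this proves the uniform tightness.

Shifting time, we obtain the limits $W(t)$. They form a stationary process, because $W(t)$ is a fixed functional of the Brownian increments before time $t$. Finally, $W(t) = \Phi_{s,t}W(s)$ by Lemma~\ref{comp}(c) and (e). \qed

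\subsection{Dependence on the speed}

We return to the original coefficients. Let $Z^v$ be the gap process of $W^v$, and let $\pi_v$ be the law of $Z^v(0)$. Since $W^v(0)$ depends only on the past, $\pi_v$ is stationary. Every configuration satisfies $\ol{y}_k \le y_k \le 2\ol{y}_{2k} - \ol{y}_k$. So \eqref{reg} gives
\begin{equation}\label{profile}
\sup_k|W^v_k(0) - Q_k(v)| < \infty\quad\text{a.s.}
\end{equation}
In particular, $\pi_v(D_v) = 1$.

\begin{lemma}\label{loc}
Let $Y$ and $Y'$ have initial conditions independent of the future Brownian increments, with $z \le z'$. For $R, \eps > 0$ and each $k$,
$$
\MP(z_k \le R,\ z'_k - z_k \ge \eps) \le C(R, \eps)\,\ME\bigl[L_k(1) - L'_k(1)\bigr].
$$
\end{lemma}

\begin{proof}
Let $\beta(t) := (g_{k+1} - g_k)t + \si_{k+1}B_{k+1}(t) - \si_kB_k(t)$. The event $\{\beta(1) \le -R - \eps\}$ is independent of the initial conditions, and its probability is bounded below. Suppose it occurs together with the event in the statement. Since $0 \le Z_k \le z_k + \beta + L_k$, we have $L_k(1) \ge \eps$.

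By Lemma~\ref{comp}(b), all $\Lambda_i := L_i - L'_i$ are nondecreasing, so $Z'_k - Z_k \ge \eps - \Lambda_k$. If $\Lambda_k(1) < \eps$, then $Z'_k > 0$ on $[0, 1]$. But then $\Lambda_k(1) = L_k(1) \ge \eps$, a contradiction. Hence $\Lambda_k(1) \ge \eps$.
\end{proof}

\begin{prop}\label{family}
(a) For $v < v_*$, the gaps $Z^v_k(t)$ are nondecreasing in $v$, and continuous in $v$ in probability.

(b) As $v \to -\infty$, each $Z^v_k(0)$ tends to zero in probability.

(c) If $v_* = G_k/k$ for some $k$, then $Z^v_k(0) \to \infty$ in probability as $v \uparrow v_*$.

(d) Let $v_* \in \CV$. Then $Z^{v_*} := \lim_{v \uparrow v_*}Z^v$ is finite, and its law $\pi_{v_*}$ is a stationary gap distribution carried by $D_{v_*}$. Infinitely many $N$ satisfy the condition of Proposition~\ref{known}(b). Along these $N$, the finite-dimensional marginals of $\pi^{(N)}$ converge to those of $\pi_{v_*}$.
\end{prop}

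\begin{proof}
If two random variables have the same law, and their difference has an integrable positive part, then this difference has mean zero. This is seen by truncating both variables. Apply it to $\ol{W}^v_k(1) - v$ and $\ol{W}^v_k(0)$, and sum \eqref{SDE} over the first $k$ ranks. We get
\begin{equation}\label{meanL}
\ME L_k(1) = 2(G_k - kv)\quad\text{under } \pi_v.
\end{equation}
The same argument, applied to $\ol{Y}_k - \ol{Y}_N$, gives \eqref{meanL} under $\pi^{(N)}$, with $v = G_N/N$.

(a) Monotonicity passes from the gaps of $q(v)$ to $Z^v$ by Lemma~\ref{comp}(b). Continuity follows from Lemma~\ref{loc} and \eqref{meanL}.

(b) Multiply space by $|v|$ and time by $v^2$. This turns $W^v$ into the stationary system of speed $-1$ for the drifts $g_k/|v|$ and the same $\si_k$. For $|v| \ge 2\kappa$, the uniform tightness in Proposition~\ref{constr} applies. So $|v|Z_k^v(0)$ is tight.

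(c) Apply Lemma~\ref{loc} to $W^v(0)$ and its truncation to $k$ particles. We get $\MP(Z_k^v(0) \le R) \le C(R)(G_k - kv) \to 0$.

(d) The condition of Proposition~\ref{known}(b) says that $G_N/N$ is a record minimum. There are infinitely many such $N$, and $G_N/N \to v_*$ along them. By Lemma~\ref{comp}(b), the gaps $Z^v(t)$ are dominated by those of the system truncated to $N$ particles at time $0$. Letting $t \to \infty$, we obtain a coupling of $z \sim \pi_v$ and $z' \sim \pi^{(N)}$ with $z \le z'$. Thus $Z^{v_*}$ is finite. In this coupling, Lemma~\ref{loc} and \eqref{meanL} give
$$
\MP(z_k \le R,\ z'_k - z_k \ge \eps) \le 2k\,C(R, \eps)\,(G_N/N - v),\qquad k < N.
$$
Let $v \uparrow v_*$ and $N \to \infty$ to get the convergence of marginals. Since $Z^{v_*} \ge Z^v$ for all $v < v_*$, we have $\pi_{v_*}(D_{v_*}) = 1$.

Finally, let $y^v$ be the configuration with gaps $Z^v(0)$ and $y_1^v = 0$. Then $y^v \uparrow y^{v_*}$. For large $\theta$, dominated convergence gives $\sum_k(e^{-\theta y^v_k} - e^{-\theta y^{v_*}_k}) \to 0$ a.s. By Lemma~\ref{expo}(a), $\Phi_{0,t}y^v \to \Phi_{0,t}y^{v_*}$ in probability, componentwise. So $\Phi_{0,t}y^{v_*}$ has gaps $Z^{v_*}(t)$, and $\pi_{v_*}$ is stationary.
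\end{proof}

\section{Packed Systems and Comparison of Gaps}

\subsection{The minimum of two waves}

By monotonicity, a system started from the minimum of two waves lies below both. The next lemma shows that its lowest particle is not much lower.

\begin{lemma}\label{super}
Fix $v_1, v_2 < v_*$, and let $w := \min(Q(v_1) + a_1,\, Q(v_2) + a_2)$. Then, uniformly in $a_1, a_2 \in \BR$,
$$
(\Phi_{0,t}w)_1 \ge \min(a_1 + v_1t,\, a_2 + v_2t) - o_P(t),\qquad t \to \infty.
$$
\end{lemma}

\begin{proof}
Fix $\eps > 0$ and an integer $M$. Put $\tau := t/M$ and $\beta := 1/(\eps t)$. The constants below do not depend on $\eps$, $M$, $a_1$, $a_2$. Consider the smoothed minimum
$$
f(x_1, x_2) := -\beta^{-1}\log\bigl(e^{-\beta x_1} + e^{-\beta x_2}\bigr).
$$
It lies between $\min(x_1, x_2) - \eps t$ and $\min(x_1, x_2)$. Its gradient is a probability vector, and its second derivatives are bounded by $\beta$. Define configurations
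$$
A^i(s) := Q(v_i) + a_i + v_is,\qquad \psi_k(s) := f\bigl(A^1_k(s), A^2_k(s)\bigr).
$$
We claim that for each $s$, with high probability as $t \to \infty$,
\begin{equation}\label{claim}
\ol{(\Phi_{s,s+\tau}\psi(s))}_k \ge \ol{\psi}_k(s + \tau) - C\beta\tau^2 - \tau^{3/4}\quad\text{for all } k.
\end{equation}
Given this, use $w \ge \psi(0)$ and apply \eqref{claim} $M$ times with Lemma~\ref{comp}(c). With high probability,
$$
(\Phi_{0,t}w)_1 \ge \min_i(a_i + v_it) - \eps t - Ct/(\eps M) - o(t).
$$
Choosing first $\eps$ and then $M$ proves the lemma.

To prove \eqref{claim}, fix $k$ and write $\Phi$ for $\Phi_{s,s+\tau}$. Let $(\alpha_1, \alpha_2)$ be the gradient of $f$ at $(A^1_k(s + \tau), A^2_k(s + \tau))$. Consider the tangent configuration
$$
\ell_j := \psi_k(s + \tau) + \sum_{i=1}^2\alpha_i\bigl(A^i_j(s) - A^i_k(s + \tau)\bigr).
$$
By concavity (Lemma~\ref{comp}(d)) and \eqref{wave}, with probability at least $0.9$,
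\begin{equation}\label{tang}
\ol{(\Phi\ell)}_k \ge \psi_k(s + \tau) - C.
\end{equation}

By \eqref{reg}, we have $\psi_j(s) - \psi_{2k}(s) \ge c\log(j/(2k))$ for $j \ge 2k$. Apply Lemma~\ref{expo}(c) with $\theta = 2/c$ and $J := \lceil 2ke^{(C_{\theta} + 1)\tau}\rceil$. For large $t$, with probability at least $0.9$,
\begin{equation}\label{trunc}
\ol{(\Phi\psi(s))}_k \ge \ol{(\Phi\psi(s)^{(J)})}_k - 1.
\end{equation}

Taylor's formula and \eqref{reg} give $\psi_j(s) \ge \ell_j - C\beta(\tau^2 + \log^2(j/k))$ for all $j$. Since $\sum_{j \le k}\log^2(j/k) \le 2k$ and $\log(J/k) \le C\tau$, we get
$$
\ol{\psi}_j(s) \ge \ol{\ell}_j - C\beta\tau^2 - C\beta k/j,\qquad j \le J.
$$
By Lemma~\ref{comp}(c) for $J$ particles, and because $\ell^{(J)} \ge \ell$,
$$
\ol{(\Phi\psi(s)^{(J)})}_k \ge \ol{(\Phi\ell)}_k - C\beta\tau^2.
$$
Together with \eqref{tang} and \eqref{trunc}, this shows that the median of the left-hand side of \eqref{claim} is at least $\ol{\psi}_k(s + \tau) - C\beta\tau^2 - C$. By Lemma~\ref{conc}, the claim fails with probability at most $2\sum_k\exp(-ck\sqrt{\tau})$, which tends to zero.
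\end{proof}

As a consequence, the lowest particle at time $Q'_n(v)$ depends, to first order, only on the initial positions at ranks $n^{1 + o(1)}$.

\begin{lemma}\label{tent}
Fix $v < v_*$, and let $n, t \to \infty$ so that $t/Q'_n(v) \to 1$. There are constants $c_0, C_0 > 0$ with the following property. For every small $\eps > 0$, there are configurations $w$, depending on $n$ and $t$, such that $(\Phi_{0,t}w)_1 \ge vt - o_P(t)$ and, for large $n$,
\begin{equation}\label{tenteq}
w_k \le Q_k(v) + C_0\eps^2t - c_0\eps|\log(k/n)|\quad\text{for all } k.
\end{equation}
\end{lemma}

\begin{proof}
Take $w := \min(Q(v + \eps) - \eps t,\ Q(v - \eps) + \eps t)$. The first property is Lemma~\ref{super}. By \eqref{reg}, for large $n$ we have $|Q'_n(r) - t|\le C\eps t$ whenever $|r - v| \le \eps$. For $k \le n$, therefore,
$$
w_k - Q_k(v) \le \int_v^{v + \eps}\bigl(Q'_k(r) - t\bigr)\,\md r \le C\eps^2t - c\eps\log(n/k).
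$$
For $k \ge n$, use $w_k - Q_k(v) \le \int_{v - \eps}^v(t - Q'_k(r))\,\md r$ in the same way.
\end{proof}

\subsection{A law of large numbers for packed systems}

Put
$$
\Psi_m(t) := \sup_{v < v_*}\bigl(vt - Q_m(v)\bigr).
$$
The function $Q_m$ is smooth and strictly convex. So at $t = Q'_m(v)$ we have $\Psi_m(t) = vt - Q_m(v)$ and $\Psi'_m(t) = v$.

\begin{prop}\label{LLN}
Let $t = Q'_m(v_m)$, where the $v_m$ stay in a compact subset of $(-\infty, v_*)$. Then $U^m_1(t) = \Psi_m(t) + o_P(t)$ as $m \to \infty$.
\end{prop}

\begin{proof}
Note that $t$ is of order $\log m$. Passing to a subsequence, assume that $v_m \to v$. The configuration $Q(v) - Q_m(v)$ lies below $U^m(0)$. By \eqref{wave},
$$
U^m_1(t) \ge vt - Q_m(v) - O_P(1) = \Psi_m(t) - o_P(t).
$$

For the upper bound, fix a small $\eta > 0$ and put $n := \lfloor m^{1 - \eta}\rfloor$. By \eqref{reg}, the equation $Q'_n(r) = t$ has a solution in $[v_m, v_m + C\eta]$. Along a further subsequence, these solutions converge to some $v' < v_*$, and then $t/Q'_n(v') \to 1$. For a large constant $M$, consider the configuration
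$$
p_k := Q_n(v') + M\max(\log(k/n), 0).
$$
It satisfies $p_k \le Q_k(v') + M|\log(k/n)|$.

Let $w$ be given by Lemma~\ref{tent} for the speed $v'$. Choose $\alpha \in (0, 1)$ so that $\alpha M = (1 - \alpha)c_0\eps$. Then $\alpha p + (1 - \alpha)w \le Q(v') + C_0\eps^2t$. By monotonicity, concavity and \eqref{wave},
$$
\alpha(\Phi_{0,t}p)_1 + (1 - \alpha)\bigl(v't - o_P(t)\bigr) \le v't + C_0\eps^2t + O_P(1).
$$
Since $\eps^2/\alpha \to 0$ as $\eps \to 0$, we conclude that $(\Phi_{0,t}p)_1 \le v't + o_P(t)$.

Next, $\sum_{j > m}e^{-(p_j - p_2)} \le m^{1 - M\eta}$. Take $M$ large, depending on $\eta$. Then Lemma~\ref{expo}(c), with $\theta = k = 1$ and $J = m$, shows that $(\Phi_{0,t}p^{(m)})_1 \le (\Phi_{0,t}p)_1 + 1$ with high probability. Finally, $U^m(0) + Q_n(v') \le p^{(m)}$. Therefore,
$$
U^m_1(t) \le v't - Q_n(v') + o_P(t) \le \Psi_m(t) + C\eta\log m + o_P(t).
$$
Here $C$ does not depend on $\eta$, and $\eta$ is arbitrarily small.
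\end{proof}

\subsection{From speeds to gaps}

\begin{prop}\label{sand}
Let $\eps > 0$ and $v + \eps < v_*$. For all $\la > 1$ close enough to $1$, all $K \ge 2$, and every infinite system $Y$, possibly with a random initial condition, the probabilities of the following events tend to zero as $t \to \infty$:

(A) $Y_1(\la t) - Y_K(t) \ge (v + \eps)(\la - 1)t$, and $Z_k(t) < Z^v_k(t)$ for some $k < K$;

(B) $Y_1(t) - Y_1(t/\la) \le (v - \eps)(1 - 1/\la)t$, and $Z_k(t) > Z^v_k(t)$ for some $k < K$.
\end{prop}

\begin{proof}
(A) Choose $m = m(t)$ so that $Q'_m(v + \eps/2) = t + O(1)$. By \eqref{reg}, for $\la$ close to $1$ and large $t$,
$$
[t/\la, \la t] \subseteq Q'_m\bigl([v + \eps/4, v + 3\eps/4]\bigr).
$$
So $\Psi'_m$ takes values in $[v + \eps/4, v + 3\eps/4]$ on $[t/\la, \la t]$. By Proposition~\ref{LLN}, and since $W^v_1(t) = vt + O_P(1)$, with high probability
$$
U^m_1(\la t) - U^m_1(t) < (v + \eps)(\la - 1)t,\qquad
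U^m_1(t) - U^m_1(t/\la) > W^v_1(t) - W^v_1(t/\la).
$$
Suppose that the first inequality in (A) also holds. Then Lemma~\ref{sign}(b) for $Y$ and Lemma~\ref{sign}(a) for $W^v$ give $Z_k(t) \ge Z_k^U(t) \ge Z^v_k(t)$ for $k < K$.

(B) Choose $m$ with $Q'_m(v - \eps/2) = t + O(1)$. As before, with high probability
$$
U^m_1(t) - U^m_1(t/\la) > (v - \eps)(1 - 1/\la)t,\qquad
U^m_1(\la t) - U^m_1(t) < W^v_1(\la t) - W^v_K(t).
$$
If the first inequality in (B) also holds, then Lemma~\ref{sign}(a) for $Y$ and Lemma~\ref{sign}(b) for $W^v$ give $Z_k(t) \le Z_k^U(t) \le Z^v_k(t)$ for $k < K$.
\end{proof}

\section{Proofs of Theorems~\ref{stat} and~\ref{doa}}

We prove Theorem~\ref{doa} first, for the measures $\pi_v$ constructed in Section 4. Summing \eqref{SDE} over the ranks shows that every infinite system satisfies
\begin{equation}\label{upper}
\ol{Y}_K(t) \le \ol{Y}_N(t) \le \ol{y}_N + \frac{G_N}{N}t + \frac1N\sum_{k \le N}\si_kB_k(t),\qquad K \le N.
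\end{equation}

\subsection{Proof that (i) implies (ii) and (iii)}

Let $y \in D_v$. By \eqref{reg}, for each $v' < v$ we have $y \ge Q(v') - C$. If $v < v_*$, then also $y \le Q(v') + C$ for each $v' \in (v, v_*)$. By \eqref{wave}, and by \eqref{upper} when $v = v_*$, each $\ol{Y}_K(t)/t$ tends to $v$ in probability. Hence so does each $Y_K(t)/t$. In particular, (ii) holds.

Let $v < v_*$. By Proposition~\ref{sand}, for every small $\eps$ and every $k$, with high probability
$$
Z_k^{v - 2\eps}(t) \le Z_k(t) \le Z_k^{v + 2\eps}(t).
$$
The processes $Z^{v'}$ are jointly stationary. So Proposition~\ref{family}(a) gives $Z_k(t) - Z_k^v(t) \to 0$ in probability, which implies (iii).

Let $v = v_*$. The lower bound still holds. As an upper bound, use the $k$th gap of $Y^{(N)}$, whose law converges to the $k$th marginal of $\pi^{(N)}$. For small $\eps$ and large $N$ as in Proposition~\ref{family}(d), these two bounds have nearly the same limiting law. Being ordered with high probability, they are close in probability. Again $Z_k(t) - Z_k^{v}(t) \to 0$ in probability. \qed

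\subsection{Proof that (ii) implies (i)}

Take $v' < v_*$ and $t = Q'_m(v')$. Since $y \le U^m(0) + y_m$, we have $Y_1(t) \le U^m_1(t) + y_m$. By (ii) and Proposition~\ref{LLN},
$$
y_m \ge Q_m(v') + (v - v')Q'_m(v') - o(\log m).
$$
If $v = v_*$, this proves (i). If $v < v_*$, take $v' = v$ to get
\begin{equation}\label{low}
y_m \ge Q_m(v) - o(\log m).
\end{equation}

It remains to exclude that, for some $\delta > 0$, we have $y_j \ge Q_j(v) + \delta\log j$ for infinitely many $j$. Suppose this is so. By \eqref{reg} and the monotonicity of $y$, there is $\eta \in (0, 1)$ such that, for these $j$,
\begin{equation}\label{bump}
y_k \ge Q_k(v) + \tfrac{\delta}{2}\log j,\qquad j \le k \le j^{1 + 2\eta}.
\end{equation}
Put $n := \lceil j^{1 + \eta}\rceil$ and $t := Q'_n(v)$. Take $w$ from Lemma~\ref{tent}, with $\eps$ so small that
$$
C_0\eps^2t \le \min(\delta/4,\ c_0\eps\eta/8)\log j.
$$

For $k$ as in \eqref{bump}, we get $y_k - w_k \ge (\delta/4)\log j$. For the other $k$, we have $|\log(k/n)| \ge (\eta/2)\log j$. Use \eqref{tenteq} and \eqref{low}, together with $\log k \le \log n + |\log(k/n)|$. For large $j$, this gives $y_k - w_k \ge (c_0\eps\eta/8)\log j$.

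Thus $y \ge w + \delta't$ for some $\delta' > 0$. It follows that $Y_1(t) \ge (v + \delta')t - o_P(t)$ along these times, which contradicts (ii). \qed

\subsection{Proof that (iii) implies (ii), and of the last assertion}

Suppose that $Z(t) \Rightarrow \mu$ for some probability measure $\mu$ on $\BR_+^{\infty}$. Let $b(t)$ be a median of $Y_1(t)$; it is bounded on compact time intervals. By Lemma~\ref{conc} and the tightness of the gaps, $Y_K(t) = b(t) + O_P(\sqrt{t})$ for every $K$. So Proposition~\ref{sand} gives the following, for $v' < v_*$, small $\eps > 0$, and $\la$ close to $1$:

\smallskip
(I) If $b(\la t) - b(t) \ge (v' + 2\eps)(\la - 1)t$ for arbitrarily large $t$, then $\mu \succeq \pi_{v'}$.

(II) If $b(\la t) - b(t) \le (v' - 2\eps)(\la - 1)t$ for arbitrarily large $t$, then $\mu \preceq \pi_{v'}$.
\smallskip

Let $\mu = \pi_v$. The measures $\pi_{v'}$ are distinct and increase with $v'$. So for $v < v' < v_*$, the inequality in (I) fails for all large $t$. Summing over a geometric sequence of times gives $\limsup b(t)/t \le v' + 2\eps$. Hence $\limsup b(t)/t \le v$; when $v = v_*$, this follows instead from \eqref{upper}. In the same way, (II) gives $\liminf b(t)/t \ge v$. This proves (ii).

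Now let $\mu$ be arbitrary. Given $v' < v'' < v_*$, choose $\eps < (v'' - v')/4$ small. Then either (I) applies to $v'$, or (II) applies to $v''$. Put $v := \sup\{v' < v_* : \mu \succeq \pi_{v'}\}$, so that $\mu \preceq \pi_{v''}$ whenever $v < v'' < v_*$. We apply Proposition~\ref{family} in three cases.
\begin{itemize}
\item If $v = -\infty$, then $\mu$ is the point mass at zero, by part (b).
\item If $-\infty < v < v_*$, then $\mu = \pi_v$, by part (a).
\item If $v = v_*$, then $v_* \in \CV$ by part (c). The first $N - 1$ coordinates of $\mu$ are dominated by $\pi^{(N)}$, so $\mu = \pi_{v_*}$ by part (d).
\end{itemize}
In the last two cases, $y \in D_v$ by the implications already proved. This completes the proof of Theorem~\ref{doa}. \qed

\subsection{Proof of Theorem~\ref{stat}}

Propositions~\ref{constr} and~\ref{family}, with \eqref{profile}, give part (b) and all of part (a) except uniqueness. By Theorem~\ref{doa}, a stationary distribution carried by $D_v$ equals $\pi_v$.

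For (c), let $\nu$ be a stationary gap distribution, and start the system from $y \sim \nu$. By Lemma~\ref{comp}(e), the process $Y_1$ has stationary increments. Their positive parts are integrable, because $Y_1(t) - g_1t - \si_1B_1(t)$ is nonincreasing. By the ergodic theorem, $Y_1(t)/t$ converges a.s. to a limit $V$, first along integers and then, by the same monotonicity, along all $t$. By \eqref{upper}, $V \in [-\infty, v_*]$.

By Lemma~\ref{conc}, the limit is a.s. a function $V(y)$ of the initial condition. Also $V(Z(t)) = V(Z(0))$ a.s. Therefore, conditioning $\nu$ on $\{V = -\infty\}$ or on $\{V = v_*\}$ gives another stationary distribution $\nu'$, whenever that event has positive probability.

In the first case, $Y_1(t) - Y_1(t/\la)$ has the law of $Y_1((1 - 1/\la)t)$. So Proposition~\ref{sand}(B) gives $\nu' \preceq \pi_v$ for all $v < v_*$. By Proposition~\ref{family}(b), all gaps vanish under $\nu'$, which contradicts admissibility. In the second case, Proposition~\ref{sand}(A) gives $\nu' \succeq \pi_v$ for all $v < v_*$. By Proposition~\ref{family}(c), this forces $v_* \in \CV$.

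Thus $V(y) \in \CV$ for $\nu$-almost every $y$. By Theorem~\ref{doa}, the law of $Z(t)$ converges to $\int\pi_{V(y)}\,\nu(\md y)$. But this law equals $\nu$ for all $t$. Conversely, every mixture of the $\pi_v$ is stationary. The mixing measure is unique because the sets $D_v$ are disjoint. \qed

\section{Appendix}

\subsection{A discrete scheme}

The conclusions of Lemma~\ref{comp}(a)--(d) and the implications in Lemma~\ref{sign} are preserved under limits. So it suffices to prove them for finite systems. We may also assume that the two systems have the same number $N$ of particles. Indeed, absent particles of $Y'$ or $U^m$ can be placed at $y_k + M$, with $M$ so large that they do not meet the other particles during the time interval in question.

The gaps solve the Skorokhod problem in $\BR_+^{N-1}$ with the tridiagonal matrix $R$ which has $1$ on the diagonal and $-1/2$ next to it. The solution is a Lipschitz function of the driving path in the uniform norm, also for paths with jumps; see \cite{HR} and \cite[Section 14.2]{W}. We may therefore replace the driving paths by step functions. At each jump, the same vector is added to both configurations. Then order is restored by adding to $L$ the least vector $\ell \ge 0$ with $z + R\ell \ge 0$.

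Let $T_k$ be the operation which replaces $y_k$ and $y_{k+1}$ by their mean if $y_k > y_{k+1}$, and does nothing otherwise. It adds $z_k^- = \max(-z_k, 0)$ to $\ell_k$. Apply $T_1, \ldots, T_{N-1}$ cyclically, starting from $\ell = 0$. The off-diagonal entries of $R$ are nonpositive, so by induction $\ell$ never exceeds the least solution. It increases, and its limit satisfies $z + R\ell \ge 0$. Hence it converges to the least solution. So we only need to examine the effect of a single $T_k$.

Put $\Delta := y' - y$ and $d_k := \Delta_{k+1} - \Delta_k = z'_k - z_k$. We have $z_k^- - (z'_k)^- = \rho d_k$ for some $\rho \in [0, 1]$. Applying $T_k$ to both vectors adds $\rho d_k/2$ to $\Delta_k$ and subtracts the same amount from $\Delta_{k+1}$. Thus
\begin{equation}\label{dstep}
d_k \mapsto (1 - \rho)d_k,\qquad d_{k \pm 1} \mapsto d_{k \pm 1} + \rho d_k/2.
\end{equation}

\subsection{Proof of Lemma~\ref{comp}}

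The operation $T_k$ does not decrease $\min_i\Delta_i$, which gives (a). By \eqref{dstep}, it preserves the inequality $d \ge 0$, and in that case it adds $\rho d_k \ge 0$ to $L_k - L'_k$. This gives (b).

In terms of the sums $s_k = k\ol{y}_k$, with $s_0 = 0$, the operation $T_k$ is
$$
s_k \mapsto \min\bigl(s_k,\ (s_{k-1} + s_{k+1})/2\bigr).
$$
This map is monotone and concave, and commutes with adding an affine function of the index. The inequality $s_k \le s'_k + ak + b$ holds at $k = 0$ because $b \ge 0$. This gives (c) and (d).

Part (e) is clear for finite systems. For infinite ones, both sides equal
$$
\inf_{M, N}\Phi_{s,t}\bigl[(\Phi_{r,s}y^{(N)})^{(M)}\bigr],
$$
by monotonicity and by the continuity of the $M$-particle system in its initial condition. \qed

\subsection{Proof of Lemma~\ref{sign}}

Take $Y' = U^m$, completed as above. Initially $d_k \le 0$ for $k < m$, while $d_m > 0$ and $d_k = 0$ for $k > m$. In particular,
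\begin{equation}\label{pattern}
\text{there are no } i < j \text{ with } d_i > 0 > d_j.
\end{equation}
This property survives \eqref{dstep}. Indeed, suppose that $d_k > 0$. Then $d_j \ge 0$ for all $j \ge k$, both before and after the step. A violating pair after the step would have $i < j \le k - 1$. But then $d_i$ was unchanged and $d_j$ did not decrease, so this pair violated \eqref{pattern} before the step. The case $d_k < 0$ is symmetric, and for $d_k = 0$ nothing changes.

(a) The hypothesis says that $\Delta_1(t) > \Delta_1(s)$. The entry $\Delta_1$ can increase only at a step $T_1$ with $d_1 > 0$. At such a step, $d \ge 0$ by \eqref{pattern}, and this inequality persists until time $t$.

(b) The hypothesis gives $\Delta_1(t) < U^m_1(s) - Y_K(s) \le \min_{k \le K}\Delta_k(s)$. Since $\min_i\Delta_i$ is nondecreasing in time, there is $j > K$ with $\Delta_j(s) < \Delta_K(s)$. Hence $d_i(s) < 0$ for some $i \ge K$. By \eqref{pattern}, $d_k(s) \le 0$ for all $k < K$. \qed

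\subsection{Proof of Lemma~\ref{conc}}

Shift the Brownian paths by a Cameron--Martin function $h = (h_i)_{i \ge 1}$, and write $|\cdot|$ for the $\ell^2$ norm. In the discrete scheme, an increment $\delta h$ of $h$ changes $s_j$ by at most
$$
\kappa\sqrt{j}\,|\delta h| \le \kappa\,|\delta h|\,\frac{j + k}{2\sqrt{k}}.
$$
The right-hand side is affine in $j$, and nonnegative at $j = 0$. As in the proof of Lemma~\ref{comp}(c), such bounds are preserved by the scheme, and they add up over the increments. So $k\ol{Y}_k(t)$ changes by at most
$$
\kappa\sqrt{k}\int_0^t|\dot h(r)|\,\md r \le \kappa\sqrt{kt}\,\Bigl(\int_0^t|\dot h(r)|^2\,\md r\Bigr)^{1/2}.
$$
This bound passes to the limit $N \to \infty$. Thus $\ol{Y}_k(t)$ is Lipschitz along the Cameron--Martin space, with constant $\kappa\sqrt{t/k}$. The lemma is now the Gaussian concentration inequality about the median \cite{Bor}. \qed

\end{document}
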